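\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\R{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\cb{\overline c}

\begin{document}

\title{Shock merging, over-expansion, vacuum formation, and total variation blow-up for the $p$-system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that entropy solutions of the $p$-system of isentropic gas dynamics can blow up in finite time. For a smooth convex pressure law, affine on one interval, we construct a solution with Lipschitz continuous data which stays in a compact set, away from the vacuum, and whose total variation tends to infinity. For every $\gamma>1$ we also construct genuinely nonlinear laws, comparable to $v^{-\gamma}$, for which a solution with Lipschitz continuous data and positive density reaches the vacuum in finite time. For one of these laws the total variation of the velocity blows up as well. The proofs rest on a pattern in which two compressive shocks, reflected by a wall, leave the gas at rest with a density no greater than its initial one. Compressive shocks can be traced backward in time through the waves already emitted, so the pattern can be repeated infinitely often. All wave strengths and speeds are exact. In particular, the $L^1$ continuous dependence estimate known for small data fails for large data. The exact $\gamma$-law is not covered.
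\end{abstract}

\section{Introduction}

The aim of this paper is to construct entropy solutions of the $p$-system
\be\label{psystem}
\del_t v-\del_x u=0,\qquad \del_t u+\del_x p(v)=0,
\ee
whose total variation becomes infinite in finite time, and solutions which reach the vacuum in finite time. The obstacle is that rarefaction waves spread, so sharp rarefactions cannot be stored in the initial data for later use. We store only compressive shocks and create each rarefaction when it is needed, by merging two shocks. For suitable convex pressure laws, this rarefaction is strong enough to undo the whole compression that produced it.

A different route was followed by Bressan, Chen, and Zhang \cite{BCZ14,BCZ18} (see also \cite{BCZZ}). They built front tracking approximations of \eqref{psystem} whose total variation becomes arbitrarily large, or infinite in finite time. In these approximations the wave strengths are correct but the speeds are not, and the existence of an exact solution with this behavior was left open. The amplification of small waves which cross a strong shock is central in their work and plays a role here too.

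In \eqref{psystem}, $v>0$ is the specific volume and $u$ the velocity. The pressure is smooth and satisfies $p'<0\le p''$. The system is genuinely nonlinear where $p''>0$, and the vacuum corresponds to $v=\infty$. An {\sl entropy solution} is a weak solution $U=(v,u)$, continuous in time with values in $L^1_{loc}$, such that
\be\label{entropy}
\del_t\Big(\frac{u^2}2-\int^v p\Big)+\del_x\big(u\,p(v)\big)\le 0 .
\ee
Since $p$ is convex, a jump satisfies \eqref{entropy} if and only if it satisfies Wendroff's condition \cite{Wendroff}.

For data with small total variation, global solutions exist \cite{Glimm,BB} and satisfy
\be\label{L1}
\|U'(t)-U(t)\|_{L^1(\R)}\le C\,\|U'(0)-U(0)\|_{L^1(\R)} .
\ee
Our starting point is the work of LeFloch \cite{LeFloch}, who derived \eqref{L1} for \eqref{psystem} with a general pressure law by the Haar method. His sign condition on the averaged matrix holds for shocks of any amplitude, and he announced that the method extends to large total variation. The bounds on his weights depend on $\sup_t TV(U(t))$. One is thus led to ask whether this quantity is controlled by the data.

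This is an old problem; see Bressan \cite{Bressan}. The answer is positive for $p=1/v$ (Nishida \cite{Nishida}), under Bakhvalov's condition \cite{Bakhvalov}, for $p=v^{-\gamma}$ when $(\gamma-1)TV(U(0))$ is small (Nishida and Smoller \cite{NS}), and for genuinely nonlinear laws when the amplitude is small (Glimm and Lax \cite{GL}). Chen and Jenssen \cite{CJ} showed that Nishida's argument has no direct analogue for $\gamma>1$. Blow-up is known for certain systems of three equations (Jenssen \cite{Jenssen}, Baiti and Jenssen \cite{BJ}). We know of no earlier example for a strictly hyperbolic system of two equations.

A related question is whether a vacuum can appear at a positive time; see Liu and Smoller \cite{LS}. For polytropic gases, the density of a Lipschitz continuous solution stays positive (Lin \cite{Lin}, Chen, Pan, and Zhu \cite{CPZ}). In the non-isentropic equations, merging shocks can produce a vacuum at once (Chen, Endres, and Jenssen \cite{CEJ}). For \eqref{psystem} with $p''>0$ and shocks present, the question has to our knowledge remained open.

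\medskip

The paper proceeds as follows.
\begin{enumerate}
\item We collect the formulas for head-on interactions (Section~\ref{sec2}). They can be solved backward in time, and the pressure drop across a rarefaction never decreases when it crosses a shock.
\item We exhibit, for a class of convex laws, two compressive shocks whose reflection at a wall brings the gas back to its initial state, or to a prescribed state of lower density (Section~\ref{sec3}).
\item We show how to add a shock to the initial data so that it arrives near the wall at a prescribed time with a prescribed strength, without changing the solution ahead of it (Section~\ref{sec4}).
\item We repeat the pattern on smaller and smaller scales. The main estimate is that the shocks added to the data have finite total strength (Section~\ref{sec5}).
\item We deduce the main results (Section~\ref{sec6}). For a smooth convex law which is affine on one interval, {\sl the total variation blows up in finite time while the solution stays in a compact set} (Theorem~\ref{thmTV}). For genuinely nonlinear laws comparable to $v^{-\gamma}$, {\sl a vacuum forms in finite time, and the total variation of $u$ may blow up} (Theorem~\ref{thmVac}). The data are Lipschitz continuous in all cases.
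\end{enumerate}

The pressure laws are designed for the purpose. Section~\ref{sec7} states what is left open.

\section{Shock waves and Riemann invariants}\label{sec2}

\subsection{Compressive shocks and rarefaction waves}

We use the value $q=p(v)>0$ of the pressure as a coordinate, and prescribe the law through
$$
m(q):=-\frac{dv}{dq}=\frac1{c(q)^2},\qquad v(q)=\int_q^\infty m,
$$
where $c$ is the sound speed. The function $m$ is smooth, positive, and non-increasing, and $p''>0$ exactly where $m'<0$. We always assume that $m$ is integrable at infinity and that $\sqrt m$ is not. Let $h$ be a primitive of $\sqrt m$. The Riemann invariants
$$
r=u-h,\qquad s=u+h
$$
of a Lipschitz continuous solution satisfy $\del_tr-c\,\del_xr=0$ and $\del_ts+c\,\del_xs=0$.

If pressure and volume are measured in units $\alpha$ and $\beta$, the system keeps its form provided velocities are measured in the unit $\omega=\sqrt{\alpha\beta}$ and wave speeds in the unit $\kappa=\sqrt{\alpha/\beta}$. The unit of length remains free.

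For $a\le b$ set
$$
\Phi(a,b):=\Big((b-a)\int_a^b m\Big)^{1/2}.
$$
This function is strictly increasing in $b$ and strictly decreasing in $a$. The Cauchy--Schwarz inequality and the monotonicity of $c$ give, for $a\le b\le d$,
\be\label{super}
\Phi(a,b)+\Phi(b,d)\le\Phi(a,d),
\ee
\be\label{Phih}
h(b)-h(a)\le\Phi(a,b)\le\frac{c(b)}{c(a)}\big(h(b)-h(a)\big).
\ee

By a {\sl shock} we always mean a compressive jump: the pressure $q_1$ behind it exceeds the pressure $q_0$ in front of it. A $1$-shock moves to the left and a $2$-shock to the right. In both cases
$$
u_{\rm left}-u_{\rm right}=\Phi(q_0,q_1),
$$
and the absolute value $\sigma=(q_1-q_0)/\Phi(q_0,q_1)$ of the speed lies in $[c(q_0),c(q_1)]$. Such jumps satisfy \eqref{entropy}. Writing $[h]=h(q_1)-h(q_0)$, we have
\be\label{jumps}
\begin{aligned}
&\text{$1$-shock:}&& r_{\rm left}-r_{\rm right}=\Phi+[h],&& s_{\rm left}-s_{\rm right}=\Phi-[h]\ge0,\\
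&\text{$2$-shock:}&& s_{\rm left}-s_{\rm right}=\Phi+[h],&& r_{\rm left}-r_{\rm right}=\Phi-[h]\ge0.
\end{aligned}
\ee

A {\sl $1$-rarefaction} is a Lipschitz continuous simple wave in which $s$ is constant and the pressure is non-increasing from left to right. It is constant along straight lines of slope $-c$, and it is bounded by two such lines, its {\sl head} on the left and its {\sl tail} on the right.

We work on the half-line $x<0$, with the wall condition $u=0$ at $x=0$. Extending $v$ evenly and $u$ oddly then gives an entropy solution on the whole line.

\subsection{Head-on interactions}

Suppose that a $2$-shock and a $1$-shock run toward each other into a state with pressure $q_0$, with pressures $q_-$ and $q_+$ behind them. They emerge from the collision as two shocks, enclosing a state with pressure $q_*$, precisely when $q_*>\max(q_-,q_+)$ and
\be\label{cross}
\Phi(q_0,q_-)+\Phi(q_0,q_+)=\Phi(q_-,q_*)+\Phi(q_+,q_*).
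\ee
Reflection at the wall is the case $q_-=q_+$.

\begin{lemma}[Crossing of two shocks]\label{lemCross}
\begin{enumerate}
\item Given $q_-,q_+>q_0$, equation \eqref{cross} has a unique solution $q_*>\max(q_-,q_+)$.
\item Given $q_0<q_+<q_*$, it has a unique solution $q_-\in(q_0,q_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{cross} is increasing and unbounded in $q_*$, and is less than the left-hand side at $q_*=\max(q_-,q_+)$. This proves the first claim. For the second, the quantity $\Phi(q_0,q_-)-\Phi(q_-,q_*)$ increases from $-\Phi(q_0,q_*)$ to $\Phi(q_0,q_*)$ as $q_-$ runs over $[q_0,q_*]$. The number $\Phi(q_+,q_*)-\Phi(q_0,q_+)$ lies strictly between these two values.
\end{proof}

\begin{lemma}[Crossing of a shock and a rarefaction]\label{lemTrans}
Fix $s_1>s_0$. Every state with $s=s_0$ is the front state of a unique $2$-shock with $s=s_1$ behind it. The pressure $q_1$ behind this shock is a smooth function of the pressure $q_0$ in front, and $dq_1/dq_0\ge1$.
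\end{lemma}

\begin{proof}
By \eqref{jumps}, $q_1$ is the unique root of $\Phi(q_0,q_1)+h(q_1)-h(q_0)=s_1-s_0$. With $c_i=c(q_i)$ we have
$$
\frac{\del\Phi}{\del q_1}=\frac1{2\sigma}+\frac{\sigma}{2c_1^2},\qquad
\frac{\del\Phi}{\del q_0}=-\frac1{2\sigma}-\frac{\sigma}{2c_0^2}.
$$
Differentiating the equation gives $(1+\sigma/c_1)^2\,dq_1=(1+\sigma/c_0)^2\,dq_0$, and $c_0\le c_1$.
\end{proof}

\section{Two compressive shocks can rarefy the gas}\label{sec3}

\subsection{A class of pressure laws}

Fix once and for all
$$
k=10^3,\qquad Q=5k^5,\qquad K=k^6,\qquad L=k^7,
$$
and consider the polygonal law given by
$$
m_*(q)=\begin{cases}k^8,&q\le2,\\ k^4,&2<q\le k^2,\\ 1,&q>k^2.\end{cases}
$$

\begin{definition}\label{close}
Let $0<\eps\le1/8$. A smooth law $m$ is {\rm $\eps$-close} if $m'<0$ on $[1,4k^5]$, and $|m-m_*|\le\eps$ at all points of $[1,L]$ whose distance to $\{2,k^2\}$ exceeds $\eps$. For such a law we set
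$$
\eta:=\frac{c(L)}{c(Q)}-1 .
$$
\end{definition}

In this section $h$ is normalized by $h(1)=0$. An $\eps$-close law satisfies
\be\label{hot}
c(L)\le2,\qquad c(L)\le(1+2\eps)\,c(k^2+1),\qquad h(L)>2K .
\ee
In particular $0\le\eta\le2\eps$. The value $\eta=0$ is allowed.

\subsection{The states}

We write $q_Z,u_Z$ for the pressure and velocity of a state $Z$, and abbreviate $\Phi(q_Z,q_{Z'})$ and $h(q_Z)$ to $\Phi(Z,Z')$ and $h(Z)$. Let $A$ be the state at rest with $q_A=1$. Two $2$-shocks move toward the wall. The first takes $A$ to a state $B$ with $q_B=3/2$. The second takes $B$ to a state $D$, where $q_D\in[k^2/2,k^2+1]$ is a parameter. Four interactions follow.
\begin{enumerate}
\item The first shock is reflected as a $1$-shock $R'$, leaving a state $C$ at rest.
\item The second shock crosses $R'$, which produces a state $E$.
\item The second shock is reflected as a $1$-shock $R''$, leaving a state $M$ at rest.
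\item The shock $R''$ overtakes $R'$. The outcome is a $1$-shock $R$ from $D$ to a state $P$, and a centered $2$-rarefaction between $P$ and $M$.
\end{enumerate}
The corresponding equations are
\be\label{states}
\begin{aligned}
u_B&=\Phi(A,B)=\Phi(B,C),& u_D&=u_B+\Phi(B,D),\\
u_E&=\Phi(C,E)=u_D-\Phi(D,E),& u_E&=\Phi(E,M),\\
u_P&=u_D-\Phi(D,P)=h(P)-h(M).
\end{aligned}
\ee
The states $C,E,M$ are given by Lemma~\ref{lemCross}. The function $q\mapsto\Phi(D,q)+h(q)$ is increasing. It is less than $u_D+h(M)$ at $q_D$ and, by \eqref{super}, at least $u_D+h(M)$ at $q_M$. So the last equation has a unique root $q_P\in(q_D,q_M]$.

The $2$-rarefaction carries the value $s(P)=2h(P)-h(M)$ to the wall, where $s=h$. The next lemma says that this value can be made equal to $h(A)=0$, or smaller.

\begin{lemma}[Over-expansion]\label{lemOver}
There is $\eps_0>0$ with the following property. If $m$ is $\eps$-close with $\eps\le\eps_0$, and $H\in[-2k^4,0]$, then $q_D$ can be chosen so that
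\be\label{over}
2h(P)-h(M)=H,\qquad k^2+1<q_P<q_M<4k^5 .
\ee
Moreover, $|u|+h\le K$ at the seven states, and
\be\label{thresh}
s(D)+\Phi(D,Q)+h(Q)\le K .
\ee
\end{lemma}

\begin{proof}
1. We first solve \eqref{states} for $m=m_*$. Then $q_C=2$, $u_B=k^4/2$, $h(C)=k^4$, and $h(k^2+1)<2k^4$. For all values of the parameter,
$$
\Big(\frac{k^2}2-\frac32\Big)\frac{k^8}2\le\Phi(B,D)^2\le k^2\Big(\frac{k^8}2+k^6+1\Big),
$$
hence $k^5/3\le u_D\le k^5$.

We have $q_E>k^2$. This is clear if $q_D\ge k^2$. Otherwise it follows from $\Phi(C,k^2)+\Phi(D,k^2)<2k^4<u_D$. Since $q_C<q_D$ we have $\Phi(C,E)\ge\Phi(D,E)$, so $u_D/2\le u_E\le u_D$. Also $h(E)\le h(C)+u_E$ by \eqref{Phih}. As $m_*$ is constant above $k^2$, we have $h(M)=h(E)+u_E$. Therefore
\be\label{hM}
k^5/6\le h(M)\le 3k^5 .
\ee
It follows that $q_M\le k^2+3k^5$ and that $|u|+h\le4k^5$ at the seven states. Finally $\Phi(D,Q)^2\le Q(k^6+Q)\le6k^{11}$, so the left-hand side of \eqref{thresh} is less than $100k^5=K/10$.

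2. We keep $m=m_*$ and consider the two ends of the parameter interval. Let $q_D=k^2/2$. Then $\Phi(D,P)\le u_D+h(M)\le4k^5$, while $\Phi(D,P)^2\ge(q_P-k^2)k^6/2$. Thus $q_P\le k^2+32k^4$ and $h(P)\le34k^4$, which gives
$$
2h(P)-h(M)\le68k^4-k^5/6<-90k^4 .
$$
Let now $q_D=k^2+1$. Then $m_*$ is constant on $[q_D,q_M]$ and $\Phi(D,M)=u_D$. Hence $P=M$ and $2h(P)-h(M)\ge k^5/6$.

3. As $\eps\to0$, the functions $\Phi$ and $h$ of an $\eps$-close law converge uniformly, for pressures in $[1,L]$, to those of $m_*$. Each unknown pressure in \eqref{states} is the unique root of a continuous, strictly monotone function. So the states are continuous in $q_D$ and converge, uniformly in $q_D$, to those found above.

For small $\eps$, the upper bounds in the lemma therefore hold, together with $h(M)>k^5/7$ and $h(k^2+1)<3k^4$. The quantity $2h(P)-h(M)$ is less than $-2k^4$ at one end of the parameter interval and positive at the other, so it takes the value $H$. For this parameter, $h(P)=(h(M)+H)/2$ lies strictly between $3k^4$ and $h(M)$.
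\end{proof}

\subsection{The wave pattern}

The law is almost affine between $P$ and $M$, so the $2$-rarefaction is thin. This lets it reflect completely at the wall before it can reach $R$.

\begin{proposition}[The basic pattern]\label{propPattern}
Let $m$ be $\eps$-close with $\eps\le\eps_0$, and let $A'$ be a state at rest such that
\be\label{target}
-2k^4\le h(A')\le0,\qquad 16\,\eps\le c(A') .
\ee
Choose the states by Lemma~\ref{lemOver} with $H=h(A')$. There are $\theta>0$ and an entropy solution on $[0,\theta]\times(-\infty,0]$ with the following properties.
\begin{enumerate}
\item At $t=0$ it consists of the states $D,B,A$, separated by two $2$-shocks.
\item At $t=\theta$ it consists, from left to right, of $D$, the shock $R$, $P$, a $1$-rarefaction $F$, and $A'$.
\item The shock $R$ is born at $x=-1$. The head of $F$ leaves the wall at time $\theta-1/4$, and its tail no later than $\theta-1/8$.
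\item Everywhere $h\ge h(A')$, $s\le K$, $r\ge-K$, and $q\le q_M$. Away from shocks, $r$ is non-decreasing in $x$. The invariant $s$ is non-increasing in $x$ outside the $2$-rarefaction, and non-decreasing inside it.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Place the second shock far enough behind the first that the first reaches the wall before being overtaken. The first three interactions then occur. The speed of $R''$ is at least $c(E)$, and after the crossing that of $R'$ is strictly less than $c(E)$, because $m'<0$. So they merge. After a dilation of $(t,x)$, they merge at a point $(t_0,-1)$. The head of the centered $2$-rarefaction reaches the wall at the time $t_1=t_0+1/c(M)$.

2. We construct the reflection by Riemann's hodograph method (see \cite{CF}). On the square $-h(M)\le r\le-H$, $H\le s\le h(M)$, we seek $t(r,s)$ and $x(r,s)$ with
$$
\del_rx=c\,\del_rt,\qquad \del_sx=-c\,\del_st .
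$$
Put $\dot c=dc/dh\ge0$, $\xi=-\del_st$, and $\zeta=\del_rt$. The compatibility condition is the linear system
\be\label{hodo}
\del_r\xi=-\del_s\zeta=\frac{\dot c}{4c}\,(\xi+\zeta).
\ee
The side $r=-h(M)$ corresponds to the $1$-characteristic which leaves $(t_1,0)$ and crosses the centered wave. Along it $t=t_0+(c\,c(M))^{-1/2}$, so $\xi>0$ there, since $\dot c>0$ between $P$ and $M$. On the side $s=h(M)$ we prescribe the mirror image of these data.

This Goursat problem has a smooth solution on the square, and \eqref{hodo} shows that $\xi$ and $\zeta$ remain positive. Thus $t$ increases with $r$ and decreases with $s$, while $x$ increases with both. So $(r,s)\mapsto(t,x)$ is one-to-one, with non-zero Jacobian. Its inverse is a smooth solution in which $r$ and $s$ increase with $x$. By symmetry, $x=0$ on the diagonal $r+s=0$, where $u=0$. We keep the half $r+s\le0$.

3. The side $s=H$ is the continuation of the tail of the $2$-rarefaction. Along it $r$ increases from $-h(M)$ to $-H$. The straight $1$-characteristics issuing from it form a $1$-rarefaction $F$ from $P$ to $A'$.

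At time $t_1$ the tail of the $2$-rarefaction is at the distance $1-c(P)/c(M)\le2\eps$ from the wall, by \eqref{hot}. Its speed is never less than $c(A')$. By \eqref{target} it reaches the wall by the time $t_1+1/8$, and this is when the tail of $F$ leaves.

Set $\theta=t_1+1/4$. Since $c\le2$, up to time $\theta$ the head of $F$ stays in $x\ge-1/2$, so it does not meet $R$. The last item of the proposition follows from the construction and \eqref{jumps}.
\end{proof}

\section{Inserting a shock backward in time}\label{sec4}

To repeat the pattern we need two new incoming shocks, and these must cross all the waves emitted before. We describe the region in which this takes place.

\begin{definition}\label{outgoing}
An entropy solution $U$ on $[0,\tau]\times(-\infty,0]$ is {\rm outgoing to the left of} a continuous, piecewise $C^1$ curve $x=\Gamma(t)\le0$ if the following hold.
\begin{enumerate}
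\item On each piece, either $\Gamma'\le0$ or $0<\Gamma'\le c\big(U(t,\Gamma(t)-)\big)$.
\item In $\{x<\Gamma(t)\}$, the solution consists of constant states separated by finitely many disjoint $1$-shocks and $1$-rarefactions. Each of these waves starts on $\Gamma$ and continues, along straight lines, up to time $\tau$.
\end{enumerate}
\end{definition}

\begin{example}\label{exPattern}
The basic pattern is outgoing, with the two waves $R$ and $F$. The curve $\Gamma$ follows the second incoming shock until it meets $R'$, then $R'$ up to the merging point, then the tail of the $2$-rarefaction, and finally the wall.
\end{example}

\begin{lemma}[Insertion of a shock]\label{lemInsert}
Let $U$ be outgoing to the left of $\Gamma$. Let $x_0<\Gamma(\tau)$ lie to the right of all the outgoing waves at time $\tau$, in a constant state $Z$. Let $Z'$ be the state behind a $2$-shock with front state $Z$. Then there are a curve $x=\Sigma(t)$, with $\Sigma(\tau)=x_0$ and $\Sigma<\Gamma$ on $[0,\tau]$, and for each outgoing wave a transmitted wave of the same kind starting on $\Sigma$, such that:
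\begin{enumerate}
\item Each new state is the state behind a $2$-shock whose front is the corresponding old state. The state corresponding to $Z$ is $Z'$. The new states do not depend on the positions of the waves.
\item The pressure drop across a transmitted rarefaction is at least that across the original one.
\item Suppose the transmitted waves are disjoint up to time $\tau$. Then keeping $U$ to the right of $\Sigma$, and using the new states and waves to its left, gives an entropy solution which is outgoing to the left of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $Z_0,\dots,Z_J=Z$ be the constant states of the outgoing region, from left to right. Set $Z_J'=Z'$ and proceed to the left. If $Z_{i-1}$ and $Z_i$ are separated by a shock, the second part of Lemma~\ref{lemCross} gives a state $Z'_{i-1}$ which is joined to $Z_{i-1}$ by a $2$-shock and to $Z_i'$ by a $1$-shock. If they are separated by a rarefaction, apply Lemma~\ref{lemTrans}, with $s_1=s(Z_i')$, to each state of that wave, including $Z_{i-1}$.

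This attaches to each point of the outgoing region a new state and a $2$-shock speed $\sigma(t,x)\ge c(U(t,x))$. Both are Lipschitz continuous away from the $1$-shocks.

2. Solve $\Sigma'=\sigma(t,\Sigma)$ backward from $(\tau,x_0)$. Since $\sigma>0$, the curve crosses the $1$-shocks transversally.

Suppose that, going backward, it first meets $\Gamma$ at a time $t_*\ge0$. The gap $g=\Gamma-\Sigma$ then vanishes at $t_*$ and is positive afterward. This is impossible if $\Gamma'\le0$ just after $t_*$. Otherwise both curves move to the right, so just after $t_*$ no $1$-shock lies between them. There $U$ is Lipschitz continuous, and
$$
g'\le c\big(U(t,\Gamma(t)-)\big)-c\big(U(t,\Sigma(t))\big)\le Cg .
$$
By Gronwall's lemma $g\le0$, again a contradiction.

Thus $\Sigma<\Gamma$ on $[0,\tau]$. Each outgoing wave starts to the right of $\Sigma$, ends to its left, and moves in the opposite direction. So it is crossed exactly once.

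3. From each point where $\Sigma$ crosses a shock, draw the $1$-shock joining $Z'_{i-1}$ to $Z_i'$. From each point of $\Sigma$ inside a rarefaction, draw the straight $1$-characteristic carrying the new state.

Along $\Sigma$, inside a rarefaction, the old pressure is non-increasing in time. By Lemma~\ref{lemTrans} so is the new pressure, and it drops by at least as much. Hence these characteristics do not cross one another. They leave $\Sigma$ transversally and form a $1$-rarefaction.

If the transmitted waves are disjoint, fill the regions between them with the states $Z_i'$. All jumps of the resulting function are shocks, and the speed of $\Sigma$ does not exceed the sound speed behind it.
\end{proof}

\section{An infinite cascade of interactions}\label{sec5}

Suppose we are given states at rest $A_1,A_2,\dots$ and, for each $n$, units $(\alpha_n,\beta_n)$ of pressure and volume. We call them the {\sl units of stage $n$}, and write $\omega_n$ and $\kappa_n$ for the corresponding units of velocity and wave speed. We make three assumptions.
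\begin{enumerate}
\item[(H1)] In the units of stage $n$, the state $A_n$ has pressure $1$, and the law and the state $A'=A_{n+1}$ satisfy the assumptions of Proposition~\ref{propPattern}. We denote by $\eta_n$ the number in Definition~\ref{close}.
\item[(H2)] The sequence $\omega_n$ is non-increasing, $h(A_n)$ is bounded below, and
\be\label{budget}
\sum_{i\ge n}\eta_i\,\omega_i\le\frac{\omega_n}2,\qquad n\ge1 .
\ee
\item[(H3)] $m'(q)<0$ for all large $q$.
\end{enumerate}
Here $h$ is a fixed primitive of $\sqrt m$. By (H1), the sequence $h(A_n)$ is non-increasing.

\begin{theorem}[Cascade of basic patterns]\label{thmCascade}
Under {\rm(H1)--(H3)} there are times $a_n$ increasing to some $T<\infty$, and an entropy solution on $[0,T)\times\R$, with $v$ even and $u$ odd, having the following properties.
\begin{enumerate}
\item The data are Lipschitz continuous and constant on each side of a bounded interval. The velocity and the pressure are bounded. For $t\le a_n$, the pressure is at least $q_{A_n}$ and $TV(U(t))$ is bounded.
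\item For $a_n\le t\le a_{n+1}$, the solution coincides near $x=0$ with a dilated copy of the basic pattern leading from $A_n$ to $A_{n+1}$.
\item There are disjoint intervals $I_1<J_1<I_2<J_2<\dots$ in $x<0$, accumulating at $0$, such that the solution is constant on $[a_{n+1},T)\times I_n$ and on $[a_{n+1},T)\times J_n$, with
\be\label{gap}
u|_{J_n}-u|_{I_n}=h|_{I_n}-h|_{J_n}\ge\omega_n .
\ee
\end{enumerate}
\end{theorem}

\begin{proof}
1. {\sl The construction.} Choose a state $G$ with $s(G)=s(A_1)$, whose pressure exceeds that of $A_1$ and is so high that $m'<0$ wherever $h\ge h(G)-K\omega_1$. Let $U_0$ be the simple wave whose data equal $G$ for $x\le-2$ and $A_1$ on $[-1,0]$, joined by a $1$-rarefaction $F_0$. It is outgoing to the left of the curve which follows the $2$-characteristic from $(0,-3)$ to the wall, and then the wall. Let $a_1$ be a time after this characteristic has arrived.

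For $N\ge1$, take the basic pattern from $A_N$ to $A_{N+1}$. Dilate it so that its unit of length is $\ell_N$, and start it at time $a_N$. It ends at the time $a_{N+1}=a_N+\ell_N\theta_N/\kappa_N$. The lengths $\ell_N$ are chosen in Step~3.

Suppose that $U_{N-1}$ is defined up to time $a_N$, and that its outgoing waves are $F_0,R_1,F_1,\dots,R_{N-1},F_{N-1}$, followed by the state $A_N$. Apply Lemma~\ref{lemInsert} twice with $\tau=a_N$, to insert first the leading and then the second incoming shock of the pattern. On $[a_N,a_{N+1}]$, continue with the pattern near the wall, and prolong the earlier outgoing waves along straight lines. This defines $U_N$. By Example~\ref{exPattern} it is outgoing, with two more waves $R_N$ and $F_N$.

We keep the same name for a wave and its transmitted continuations. The procedure gives an entropy solution as long as the waves which we have treated separately do not meet. The states do not depend on the positions, so we estimate them first.

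\medskip
2. {\sl Bounds on the states.} Consider the outgoing region after either insertion of stage $N$. Since $s$ is constant across $1$-rarefactions, it takes values $S_1,\dots,S_N$ there, where $S_n$ is its value in $F_{n-1}$. Thus $S_n$ is the value in front of $R_n$, and $S_{n+1}$ the value behind it. We claim that
\be\label{levels}
S_n\le b_n:=h(A_n)+K\omega_n+2K\sum_{i\ge n}\eta_i\omega_i,\qquad 1\le n\le N,
\ee
and that
\be\label{speed}
c\le2\kappa_n\quad\text{in }F_n,\qquad 1\le n<N .
\ee
By \eqref{budget} we have $b_n\le h(A_n)+2K\omega_n$. By (H1) and (H2) we have $b_{n+1}+2K\eta_n\omega_n\le b_n$.

The value $S_N$ is that of $s$ at the state $B$ or $D$ of stage $N$, so \eqref{levels} holds for $n=N$. Assume it holds for $n+1$. We work in the units of stage $n$, with $h(A_n)=0$, so that $S_{n+1}\le2K$.

Each state between $R_n$ and the tail of $F_n$ is obtained from a state of the $n$-th pattern by a chain of $2$-shocks. By \eqref{jumps} these do not lower $r$. Hence such a state has $r\ge-K$ and $h\le3K/2$. By \eqref{hot} its pressure is at most $L$, which proves \eqref{speed}.

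The state in front of $R_n$ is obtained from the state $D$ of stage $n$ by a chain of $2$-shocks. If its pressure is at most $Q$, then \eqref{jumps}, \eqref{super}, and \eqref{thresh} give
$$
S_n\le s(D)+\Phi(D,Q)+h(Q)\le K .
$$
If its pressure exceeds $Q$, both sides of $R_n$ have pressures in $[Q,L]$, and \eqref{Phih} gives
$$
S_n-S_{n+1}=\Phi-[h]\le\eta_n[h]\le2K\eta_n .
$$
In both cases \eqref{levels} follows for $n$.

Consequently, $s$ is bounded above on all states of all the $U_N$. Insertions lower neither $r$ nor the pressure. So $r$ is bounded below, and for $t\le a_n$ the pressure is at least $q_{A_n}$. In particular $u$ and $h$ are bounded, and all wave speeds are bounded by a constant $\cb$ which does not depend on $N$ or on the lengths $\ell_n$.

\medskip
3. {\sl The waves do not meet.} Set $\rho_0=1$ and $\rho_n=\ell_n\,c(A_{n+1})/(8\kappa_n)$ for $n\ge1$. Then $\rho_n\le\ell_n/4$. Let the $\ell_n$ decrease to $0$ so fast that $T=\lim a_n$ is finite and
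\be\label{scales}
\cb\,(T-a_{n+1})<\rho_n/2,\qquad n\ge0 .
\ee
At every step of the construction, the following hold.
\begin{enumerate}
\item[(a)] The shock $R_n$ lies in $x\le-\ell_n$, since it is born at $-\ell_n$ and moves to the left.
\item[(b)] For $n\ge1$, the wave $F_n$ lies in $x>-3\ell_n/4$. Indeed, its head leaves the wall at time $a_{n+1}-\ell_n/(4\kappa_n)$. By \eqref{speed} it travels at most $\ell_n/2$ before time $a_{n+1}$, and by \eqref{scales} less than $\rho_n/2$ afterward.
\item[(c)] For $t\ge a_{n+1}$, the wave $F_n$ lies in $x\le-\rho_n$. This is clear for $n=0$. For $n\ge1$, its tail leaves the wall by the time $a_{n+1}-\ell_n/(8\kappa_n)$, with a speed which is never less than $c(A_{n+1})$.
\item[(d)] For $t\ge a_{n+1}$, all waves of the stages $n+1,n+2,\dots$ lie in $x>-\rho_n/2$. Indeed, the $2$-waves reach the wall before time $T$, and the $1$-waves originate from the wall after time $a_{n+1}$. Now use \eqref{scales}.
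\end{enumerate}
By (a) and (b), $R_n$ and $F_n$ are disjoint. By (c) and (d), $F_n$ is disjoint from the $1$-waves of later stages, and the endpoints of the inserted shocks lie to the right of all outgoing waves. So Lemma~\ref{lemInsert} applies at each step.

During stage $N$, the pattern and the prolonged outgoing waves both reduce to the state $D$ on $-\rho_{N-1}<x<-\rho_{N-1}/2$. Hence they fit together, and each $U_N$ is an entropy solution.

\medskip
4. {\sl Passage to the limit.} Fix $n$, and let $N\ge n$ and $t\le a_{n+1}$. On the half-line, $s(t,\cdot)$ is non-increasing outside at most one $2$-rarefaction. So its total variation is bounded independently of $n$ and $N$. The function $r(t,\cdot)$ decreases only across shocks. There are at most $n+1$ shocks of the first family, and by \eqref{jumps} the jump of $r$ across a $2$-shock is at most that of $s$. Since $r$ is bounded, its total variation is at most $C(n+1)$.

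On $[0,a_{n+1}]$ the $U_N$ take values in a fixed compact set, and they are constant to the left of a fixed point. By \eqref{psystem} they are uniformly Lipschitz continuous in time with values in $L^1$. By Helly's theorem, a subsequence converges in $L^1_{loc}$, for every $t<T$, to an entropy solution $U$ obeying the same bounds.

For $t\le a_{n+1}$, the first shock inserted at stage $n+1$ stays at a positive distance from the wall, and nothing to its right is changed afterward. This proves the second property.

Set $I_n=(-\ell_n,-3\ell_n/4)$ and $J_n=(-\rho_n,-\rho_n/2)$. These intervals are ordered as stated, since $\ell_{n+1}<\rho_n/2$ by (d). By (a)--(d), for $N>n$ and $t\ge a_{n+1}$ the solution $U_N$ equals the constant state in front of $F_n$ on $I_n$, and the constant state behind it on $J_n$.

In the units of stage $n$, the pressure drop across $F_n$ is initially at least $q_P-1\ge k^2$. By Lemma~\ref{lemInsert} it never decreases. By \eqref{speed}, the drop of $h$ is then at least $k^2/2\ge1$. Since $s$ is constant across $F_n$, we obtain \eqref{gap} for $U_N$, and hence for $U$.

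\medskip
5. {\sl Lipschitz continuous data.} At $t=0$, the solution $U$ coincides with $U_0$ on $(-3,0]$. For $x<-3$ it is a limit of step functions made of $2$-shocks. So $r$ and $s$ are non-increasing there, and by \eqref{levels} and \eqref{jumps} each varies by at most $2K\omega_1$. Their values lie in a rectangle on which $h\ge h(G)-K\omega_1$, and hence $\dot c>0$.

Extend these data by $G$ to $x\ge-3$. The change of variables $(t,x)\mapsto(-t,-x)$ preserves \eqref{psystem} and makes $r$ and $s$ non-decreasing. Mollify them. The corresponding classical solution stays in the rectangle, and $y=\sqrt c\,\del_xs$ satisfies Lax's equation \cite{Lax}
$$
\del_ty+c\,\del_xy=-\frac{\dot c}{2\sqrt c}\,y^2 .
$$
Thus $0\le\del_xs\le C/t$, with $C$ independent of the mollification, and the same holds for $r$. The classical solution is therefore global.

Passing to the limit and returning to the original variables, we obtain a solution for $t\le0$. It is Lipschitz continuous on $t\le-\delta$ for every $\delta>0$, and it attains the data in $L^1_{loc}$ as $t\to0$. For small $|t|$ it equals $G$ near $x=-5/2$. So it can be glued to the backward continuation of the Lipschitz continuous simple wave $U_0$.

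This extends $U$, as an entropy solution, to a time $-\delta$ at which it is Lipschitz continuous. It remains to shift the origin of time and to reflect across the wall.
\end{proof}

\section{Blow-up properties}\label{sec6}

We can now state and prove the main results. In both theorems the data are Lipschitz continuous, constant on each side of a bounded interval, and bounded away from the vacuum. For every $T'<T$, the solution takes values in a compact subset of $(0,\infty)\times\R$ on $[0,T']$, and its total variation is bounded there.

\begin{theorem}[Blow-up of the total variation away from the vacuum]\label{thmTV}
There is a smooth law $p:(0,\infty)\to(0,\infty)$ with $p'<0$, affine on one compact interval and satisfying $p''>0$ elsewhere, with the following property. The system \eqref{psystem} has an entropy solution on $[0,T)\times\R$, with $T<\infty$, which takes values in a fixed compact subset of $(0,\infty)\times\R$ and satisfies
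$$
\lim_{t\to T}TV(u(t))=\lim_{t\to T}TV(v(t))=\infty .
$$
As $t\to T$, the solution converges in $L^1_{loc}$ to a function which has no one-sided limits at $x=0$.
\end{theorem}

\begin{theorem}[Vacuum formation for genuinely nonlinear laws]\label{thmVac}
Let $\gamma>1$.
\begin{enumerate}
\item There are $\lambda>1$ and a smooth law with
$$
p'<0<p'',\qquad p(\lambda v)=\lambda^{-\gamma}p(v),\qquad v>0,
$$
for which \eqref{psystem} has an entropy solution on $[0,T)\times\R$, with $T<\infty$, such that $v(t,0)\to\infty$ as $t\to T$.
\item There is a smooth law with
$$
p''>0,\qquad C^{-1}v^{-\gamma-1}\le-p'(v)\le Cv^{-\gamma-1},\qquad v>0,
$$
for which \eqref{psystem} has an entropy solution on $[0,T)\times\R$, with $T<\infty$, such that both $v(t,0)\to\infty$ and $TV(u(t))\to\infty$ as $t\to T$.
\end{enumerate}
In both cases $u$ and $1/v$ remain bounded.
\end{theorem}

In the first case $v^{\gamma+2}p''(v)$ lies between two positive constants, so the law is genuinely nonlinear uniformly at all scales. In the second case the total variation of the Riemann invariants blows up as well.

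\begin{corollary}\label{cor}
\begin{enumerate}
\item For the law of Theorem~\ref{thmTV}, there is no constant $C$ such that \eqref{L1} holds for all $t<T$ and all pairs of translates of the solution.
\item Theorems~\ref{thmTV} and~\ref{thmVac} hold also for the isentropic Euler equations in Eulerian coordinates, with the pressure $p(1/\rho)$. In Theorem~\ref{thmVac}, the density at the origin tends to zero in finite time.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thmTV}]
Let $\eps=\min(\eps_0,k^{-4}/32)$. Choose an $\eps$-close law which is constant on $[Q,L]$, satisfies $m'<0$ elsewhere, and equals $q^{-3/2}$ for very small and very large $q$. Take $A_n=A$ and $\alpha_n=\beta_n=1$ for all $n$.

Then \eqref{target} holds with $A'=A$, and $\eta_n=0$. So (H1)--(H3) are satisfied, and the solution given by Theorem~\ref{thmCascade} stays in a compact set. By \eqref{gap}, for $t\ge a_{n+1}$ the total variations of $u(t)$ and $h(t)$ are at least $n$. On a compact set, $h$ is a Lipschitz continuous function of $v$, so $TV(v(t))\to\infty$ too.

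In the region $x<-\rho_n/2$, $t\ge a_{n+1}$, each $U_N$ consists of $2n+1$ monotone waves. So $U$ is Lipschitz continuous in time there, with values in $L^1$, up to time $T$. Since $U$ is bounded, $U(t)$ converges in $L^1_{loc}$ as $t\to T$. The limit satisfies \eqref{gap} for every $n$, and so has no one-sided limits at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmVac}]
1. For large $\lambda$, define the step function
$$
\mu(q)=\lambda^{(1+\gamma)j}\,m_*(\lambda^{\gamma j}q),\qquad
2L\lambda^{-\gamma(j+1)}<q\le2L\lambda^{-\gamma j},\quad j\in\mathbb Z .
$$
We call this range of pressures the {\sl cell $j$}. Its units of pressure and volume are $\lambda^{-\gamma j}$ and $\lambda^j$, so its unit of velocity is $w_j=\lambda^{-(\gamma-1)j/2}$. In these units, $\mu$ equals $m_*$ on the cell.

Let $A^j$ be the state at rest with pressure $\lambda^{-\gamma j}$. Fix $\lambda$ so large that
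$$
2L\lambda^{-\gamma}<\tfrac12,\qquad \lambda^{1+\gamma}>k^8,\qquad w_1\le\tfrac12,\qquad w_1(2k^4+2L)\le\tfrac12k^4 .
$$
Then $\mu$ is non-increasing. For the law $\mu$, in the units of the cell $j$, we have
$$
0<h(A^j)-h(A^{j+1})\le k^4+w_1(2k^4+2L)\le\tfrac32k^4,\qquad c(A^{j+1})=k^{-4}\lambda^{-(1+\gamma)/2}.
$$

2. Let $m$ be any smooth function with $m'<0$ which, in the units of each cell, is within $\eps$ of $\mu$ at all points of the cell at a distance greater than $\eps$ from the jumps of $\mu$. Take $\eps$ small, depending on $\lambda$. Then in the units of each cell $j$ the law is $\eps$-close, and \eqref{target} holds both for $A'=A^j$ and for $A'=A^{j+1}$.

Moreover $m(q)$ is comparable to $q^{-1-1/\gamma}$. Hence $v(q)$ is comparable to $q^{-1/\gamma}$, $-p'(v)$ is comparable to $v^{-\gamma-1}$, and $h$ is bounded below.

Let $N_j\ge1$, for $j\ge0$, be integers such that
\be\label{blocks}
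N_j\,\eta^j\le1/4,
\ee
where $\eta^j$ is the number $\eta$ of the cell $j$. Let the sequence $A_n$ consist of $N_0$ copies of $A^0$, followed by $N_1$ copies of $A^1$, and so on, each with the units of its cell. If the stage $n$ belongs to the cell $j$, then
$$
\sum_{i\ge n}\eta_i\omega_i\le\frac14\sum_{l\ge j}w_l\le\frac{w_j}2 .
$$
So (H1)--(H3) hold. By Theorem~\ref{thmCascade}, the pressure at $x=0$ during stage $n$ is at most $4k^5\alpha_n$, which tends to zero. Thus $v(t,0)\to\infty$.

3. For the first claim, choose $m$ so that $m(\lambda^{-\gamma}q)=\lambda^{1+\gamma}m(q)$, which is possible because $\mu$ has this property. Then $p(\lambda v)=\lambda^{-\gamma}p(v)$. Take $N_j=1$. Condition \eqref{blocks} holds since $\eta^j\le2\eps$.

For the second claim, take $N_j=\lceil1/w_j\rceil$. Choose $m$, still with $m'<0$, so nearly constant on the interval $[Q,L]$ of each cell $j\ge0$ that \eqref{blocks} holds. Then $\sum_n\omega_n=\sum_jN_jw_j=\infty$, and \eqref{gap} gives $TV(u(t))\to\infty$.
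\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply \eqref{L1} to $U'(t,x)=U(t,x+y)$, divide by $|y|$, and let $y\to0$. This would give $TV(U(t))\le C\,TV(U(0))$ for all $t<T$, contradicting Theorem~\ref{thmTV}.

For the second claim we use Wagner's theorem \cite{Wagner}: for solutions which are bounded and bounded away from the vacuum, the bi-Lipschitz change from Lagrangian to Eulerian coordinates preserves weak solutions and the entropy inequality. We apply it on $[0,T']$ for each $T'<T$. The change of variable is monotone in $x$, so it preserves total variations. The particle $x=0$ stays at rest.
\end{proof}

\section{Concluding remarks}\label{sec7}

We make no claim about uniqueness for large data. The failure of a priori estimates does not depend on that question. Indeed, the solutions $U_N$ used for Theorem~\ref{thmTV} are made of finitely many shocks and rarefaction waves, with every interaction resolved exactly. Their ranges, their initial total variations, and their time intervals are bounded independently of $N$, while their total variation at the final time is at least $N$.

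Two cases remain open. The first is the exact law $p=v^{-\gamma}$ with $\gamma>1$. Our laws are comparable to it, but with large constants, and Lemma~\ref{lemOver} uses large variations of the sound speed over short ranges of pressure.

The second is blow-up of the total variation for a law with $p''>0$ while the solution stays away from the vacuum. In our construction $s$ drops across each shock $R_n$, and these drops must be summable. Theorem~\ref{thmTV} achieves this through the affine piece, and Theorem~\ref{thmVac} through the decay of the scales near the vacuum. We do not know whether some such degeneracy is necessary.

\end{document}
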